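# $W_3$ conformal blocks at $c=-2$ as scaling limits of connection probabilities for honeycomb webs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lafay, Le and Roussillon expressed the connection probabilities of the triple dimer model through $W_3$ conformal blocks at $c=2$. They conjectured that the blocks at other central charges govern other lattice models of $\mathfrak{sl}_3$ webs. We prove this at $c=-2$. Consider the honeycomb lattice in a Jordan domain, closed along the boundary except for $3k$ outgoing legs, and reduce it by Kuperberg's rules with loop weight $0$ and digon weight $1$. We show that the relative frequencies of all reduced webs have conformally invariant limits. These are ratios of positive, linearly independent solutions of the $W_3$ null-state equations and Ward identities, which we construct from the Knizhnik–Zamolodchikov equations.

## 1. Introduction

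In a critical planar loop model, interfaces join marked boundary points in a random link pattern. Conformal field theory predicts that the probabilities of these patterns converge to ratios of degenerate Virasoro blocks. This is known, for instance, for double dimers at $c=1$ [KW] and for uniform spanning trees at $c=-2$ [KW, LPW].

In rank two, link patterns are replaced by Kuperberg's reduced webs [Ku]. Lafay, Gainutdinov and Jacobsen studied lattice models of webs with $U_q(\mathfrak{sl}_3)$ symmetry [LGJ]. In their fully packed limit the whole honeycomb lattice is a single web. This limit goes back to Reshetikhin [R], and its relation to $W_3$ symmetry was investigated in [DEI].

On the rigorous side, Kenyon and Shi computed the connection probabilities of the triple dimer model [KS]. Lafay, Le and Roussillon identified them with $W_3$ blocks at $c=2$ [LLR], and conjectured that $W_3$ blocks at every central charge give the amplitudes of web models. As far as we know, no case with $c\ne2$ has been proved.

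### Brief description of our results

We prove the conjecture for the honeycomb web with loop weight $0$ and digon weight $1$, where $c=-2$. The result covers every Jordan domain, any number of marked points and every reduced web. We treat legs that all have the same orientation, which is the case $\varsigma=(1^n)$ of [LLR].

At $c=2$ all connection probabilities come from determinants. Our model also has determinantal quantities, which count directed spanning forests. From six points on, however, they do not determine the connection probabilities (Remark 4.5). We use them only for a priori estimates, and we identify the limit by a vector-valued Riemann–Hilbert problem.

The strategy is modelled on Smirnov's proof of Cardy's formula [S, KhS]: a bounded observable satisfies half of the Cauchy–Riemann equations, and a probabilistic estimate replaces the other half. Our observable is a diagrammatic form of the non-local currents of [BF, IWWZ]. The forests are those of Tutte's trinities [T]; a related link between webs and trees appears in [BW]. The nonpositive curvature of reduced webs comes from [Ku, FKK]. Our formula for the blocks is a rank two analogue of the reduction of Knizhnik–Zamolodchikov (KZ) solutions in [FGPP]. For the relation between $W_N$ blocks and Calogero operators, see [EPSS].

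### Organization of the paper

Section 2 states the results. Section 3 constructs the observable and Section 4 estimates it. Section 5 verifies the differential equations and is independent of Sections 3 and 4. Section 6 identifies the scaling limit.

## 2. Formulation of the main results

### 2.1. Notations

We fix $n=3k$ and set $\mathcal H_n=\{x_1<\dots<x_n\}\subset\mathbb R^n$, $q=e^{i\pi/3}$ and $\tau=q^2$. For $b>0$, which is $\beta^2$ in [LLR], let
$$c=2-24\,(b+b^{-1}-2),\qquad h=\tfrac{4b}3-1,\qquad \alpha=\tfrac{2b}3 .$$
The lattice model corresponds to $b=2/3$, so that $c=-2$ and $h=-1/9$. The letter $K$ denotes constants depending only on $n$.

### 2.2. Definitions

**Webs.** A web is an oriented trivalent graph in a disc whose vertices are sources or sinks. Edges reaching the boundary are called legs, and a component without legs is called closed. Let $\mathrm W$ be the span of the webs with $n$ outgoing legs, modulo the relations
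$$\text{loop}=0,\qquad \text{digon}=\text{edge},\qquad \text{square}=\text{sum of its two resolutions}.\tag{2.1}$$
A basis is the set $\Lambda$ of reduced webs, which have no loop, digon or square [Ku]. Its size is the number of standard tableaux of shape $(k,k,k)$. Every web expands as
$$w=\sum_{\lambda\in\Lambda}C_\lambda(w)\,\lambda,\qquad C_\lambda(w)\in\mathbb Z_{\ge0}.$$
We put $\|w\|=\sum_\lambda C_\lambda(w)$. Let $Y$ be the tripod, and let $H_i$ be the operator that merges legs $i,i+1$ and splits them again.

**The honeycomb web.** Colour the vertices of the triangular lattice of mesh $\delta$ properly by $\mathbb Z/3$. A *discrete polygon* is a Jordan domain $\Omega_\delta$ made of lattice triangles, with boundary vertices $p_1^\delta,\dots,p_n^\delta$ in counterclockwise order. We require that the arc from $p_j^\delta$ to $p_{j+1}^\delta$ has no vertex of colour $j$.

For each $j$, add a vertex $a_j$ of colour $j$, joined to $a_{j\pm1}$ and to every vertex of the $j$-th arc. The result is a properly coloured triangulation of an $n$-gon. Its dual is a web $w_\delta$ with $n$ outgoing legs, which coincides with the honeycomb lattice inside $\Omega_\delta$.

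Let $\Omega$ be a bounded Jordan domain with distinct boundary points $p_1,\dots,p_n$ in counterclockwise order. We write $\Omega_\delta\to\Omega$ if the boundary arcs converge uniformly as curves, and either $\Omega_\delta\subset\Omega$ or $\partial\Omega$ has zero area. Such approximations always exist, since each arc is only required to follow a honeycomb sublattice.

As in [LLR], boundary conditions are given by a nonzero vector $M$ of nonnegative weights, and the connection probabilities are
$$\mathrm{Pr}^M_\lambda=\frac{M_\lambda C_\lambda(w_\delta)}{\sum_\mu M_\mu C_\mu(w_\delta)}.$$
For the weights $M_\lambda=T_\rho(\lambda)$ of Section 4, the denominator counts directed spanning forests.

**The differential equations.** Define
$$\mathcal K_i=\partial_i^2+\alpha\sum_{j\ne i}\Big(\frac{\partial_j}{x_j-x_i}-\frac h{(x_j-x_i)^2}\Big),$$
$$\mathcal D^{(m)}=\partial_m^3-b\sum_{i\ne m}\Big(\frac{\mathcal K_i+\partial_m\partial_i}{x_m-x_i}-\frac{(1-\alpha)\partial_i-h\partial_m}{(x_m-x_i)^2}-\frac{h(4-\alpha)}{3(x_m-x_i)^3}\Big),$$
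$$\mathcal M_p=\sum_i\Big(p(x_i)\mathcal K_i+\frac{5h+1}8p'(x_i)\partial_i+\frac{h(5h+1)}{24}p''(x_i)\Big).$$
These are the $W_3$-BPZ and Ward operators of [LLR] for $\varsigma=(1^n)$, with the terms regrouped. Let $\mathcal S^{(c)}$ be the space of functions on $\mathcal H_n$ that are Möbius covariant with weight $h$, obey a power law bound, and are annihilated by all $\mathcal D^{(m)}$ and by all $\mathcal M_p$ with $\deg p\le4$.

**The conformal blocks.** Let $t_{ij}$ be the Casimir tensor of $\mathfrak{sl}_3$ for the trace form, acting in the factors $i,j$. On $\mathbb C^3\otimes\mathbb C^3$ it equals $P_{ij}-\frac13$, where $P_{ij}$ is the transposition. The KZ equations for a function with values in the invariants of $(\mathbb C^3)^{\otimes n}$ are
$$\partial_i\Psi=-b\sum_{j\ne i}\frac{t_{ij}}{x_i-x_j}\Psi.\tag{KZ}$$
Put $\gamma(x)=(1,x,x^2)$, and let $\Gamma(x)$ be the projection of $\gamma(x_1)\otimes\dots\otimes\gamma(x_n)$ onto the invariants.

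For $b=2/3$ there is an isomorphism $w\mapsto\Psi_w$ from $\mathrm W$ to the solutions of (KZ) under which the counterclockwise exchange of $x_i$ and $x_{i+1}$ acts as $e^{-7\pi i/9}(q-H_i)$. It is unique up to a scalar (Section 3.1).

**Definition 2.1.** The *pure partition functions* $\mathcal Z_\lambda$ are defined by
$$\Gamma(x)=\sum_{\lambda\in\Lambda}\mathcal Z_\lambda(x)\Psi_\lambda(x).$$

### 2.3. Main results

Our analytic result is the following.

**Theorem 1.**

1. For every $b>0$, the coordinates of $\Gamma$ in any basis of solutions of (KZ) belong to the complexification of $\mathcal S^{(c)}$.
2. For $b=2/3$, after multiplication by a common constant, the $\mathcal Z_\lambda$ are strictly positive and linearly independent elements of $\mathcal S^{(-2)}$.

Our main result is probabilistic.

**Theorem 2.** Let $\Omega_\delta\to\Omega$, and let a conformal map from $\Omega$ to the upper half-plane $\mathbb H$ send $(p_1,\dots,p_n)$ to $x\in\mathcal H_n$. Then, for every $\lambda\in\Lambda$,
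$$\lim_{\delta\to0}\frac{C_\lambda(w_\delta)}{\|w_\delta\|}=\frac{\mathcal Z_\lambda(x)}{\sum_\mu\mathcal Z_\mu(x)}.$$
Consequently, for all boundary conditions $M$,
$$\lim_{\delta\to0}\mathrm{Pr}^M_\lambda=\frac{M_\lambda\mathcal Z_\lambda(x)}{\sum_\mu M_\mu\mathcal Z_\mu(x)}.$$

## 3. A discrete holomorphic observable

In this section $b=2/3$. Webs are drawn in $\mathbb H$ with their legs at $x_1,\dots,x_n$, and morphisms are read downwards. We write $I_j=(x_j,x_{j+1})$, with $I_0$ and $I_n$ unbounded.

### 3.1. Webs and the KZ equations

Let $\mathcal C$ be the category of finite-dimensional type 1 modules over Lusztig's quantum $\mathfrak{sl}_3$ at a primitive cube root of unity. Let $V$ be the vector representation. We use two known results.

**(A)** *Webs modulo (2.1) are exactly the morphisms between tensor products of $V$ and $V^*$.* This is Kuperberg's theorem [Ku]. It persists at a root of unity because reduced webs remain independent [KK, Theorem 2], and because these tensor products have good filtrations [P].

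**(B)** *The Kazhdan–Lusztig category of affine $\mathfrak{sl}_3$ at shifted level $\kappa=-3/2$ is braided equivalent to $\mathcal C$, and Weyl modules correspond to Weyl modules* [KL]. Type $A$ has no exceptional negative levels. By the construction of that category, the morphisms from a product of Weyl modules to the unit are the solutions of the KZ equations with parameter $1/\kappa=-b$, and the braiding is analytic continuation.

Let $A=(V\otimes V^*)/\mathbf 1$, the dual Weyl module of the highest root. Since a loop vanishes, evaluation descends to a nonzero map $\pi:A\to\mathbf 1$. The twist of $A$ is a scalar, and it equals $1$ by naturality with respect to $\pi$. Put
$$E_j=\operatorname{Hom}(\mathbf 1,V^{\otimes j}\otimes A\otimes V^{\otimes(n-j)}),\qquad E=E_0 .$$
By (A) and the good filtrations, $E_j$ is the space of webs with two extra legs, modulo those in which the two extra legs are joined. Real combinations of webs form a real subspace $E_j^{\mathbb R}$.

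After taking duals, (B) identifies $\mathrm W$ with the solutions of (KZ). It identifies $E_j$ with the solutions of the KZ equations having one more point $z\in I_j$, which carries the adjoint representation. We denote by $\sigma$ the braiding that induces counterclockwise exchange. Moving $z$ from $I_j$ to $I_0$ through $\mathbb H$ is then the map
$$B_j=\sigma_{V^{\otimes j},A}\otimes1:E_j\to E.$$
We say that $A$ passes *over* the strands in this crossing.

The exchange of two copies of $V$ has the eigenvalues of $Pe^{-i\pi bt}$. Hence
$$\sigma_{V,V}=e^{-7\pi i/9}(q-H),$$
and the same formula holds for $V^*$. Since $H^2=H$ and $q+q^{-1}=1$, complex conjugation reverses crossings. Thus $\overline{B_j}$ moves $z$ through the lower half-plane.

The Hecke module $\mathrm W$ is a Specht module, generated by $Y^{\otimes k}$ [DJ]. The only vectors of $V^{\otimes3}$ fixed by $H_1$ and $H_2$ are the multiples of $Y$. So every endomorphism of $\mathrm W$ commuting with the $H_i$ is a scalar, which gives the uniqueness stated in Section 2.2.

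Finally, $\pi$ corresponds to a map from the vacuum module to the Weyl module of the adjoint representation. The latter has lowest conformal weight $3/\kappa=-2$, so the vacuum is sent to a vector of degree two. Moving the currents to the other points, we see that $\pi$ acts on values of solutions by an operator
$$\Pi(x,z)=\sum_{r,s}\frac{\Pi_{rs}}{(z-x_r)(z-x_s)}.\tag{3.1}$$
The $\Pi_{rs}$ are constant, and $\Pi$ is equivariant under permutations of the $x_r$.

### 3.2. The observable

For $U=V$ or $V^*$, the web basis shows that $\operatorname{Hom}(U,A\otimes U)$ is one-dimensional. It has a real generator $\eta$ with $(\pi\otimes1)\eta=\mathrm{id}$.

**Definition 3.1.** Let $e$ be an edge of a web $w$. Insert $\eta$ on $e$, and lead the strand $A$ to $I_0$ over everything it meets. The result is $F(w,e)\in E$.

The route of the strand is irrelevant because the twist of $A$ is trivial. The side on which it leaves $e$ is irrelevant by the uniqueness of $\eta$. The observable is compatible with the relations (2.1) applied away from the insertion.

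**Lemma 3.2.**

1. We have $\pi F(w,e)=w$. If $w$ has a closed component, then $F(w,e)=0$.
2. If $e$ borders the face adjacent to $I_j$, then $F(w,e)\in B_jE_j^{\mathbb R}$. If $e$ is a leg, then $F(w,e)$ is a linear function of $w\in\mathrm W$.
3. On the four edges meeting the corners of a digon, $F$ equals its value on the edge that replaces the digon.
4. If $e_1,e_2,e_3$ surround a vertex counterclockwise, then
$$F(w,e_1)+\tau F(w,e_2)+\tau^2F(w,e_3)=0.\tag{3.2}$$

*Proof.* A nonempty closed web evaluates to $0$, and $\operatorname{Hom}(\mathbf 1,A)=0$. This gives (1). For (2), lead the strand first to $I_j$ inside the face. Statement (3) follows from the uniqueness of $\eta$.

For (4), it suffices to treat a tripod $Y\in\operatorname{Hom}(\mathbf 1,U^{\otimes3})$. Let $F_1,F_2,F_3$ be the insertions on its legs from left to right, which is the counterclockwise order. Naturality of the braiding and $(q-H_i)Y=q^2Y$ give
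$$F_{i+1}=q^2(q-H_i)^{-1}F_i=(q-q^2H_i)F_i .$$
We have $H_2F_1=F_1$. The square relation reads $H_2H_1H_2=H_2+YY^*$, and $Y^*F_1\in\operatorname{Hom}(\mathbf 1,A)=0$. Hence $H_2H_1F_1=F_1$, and therefore $H_2F_2=(q-q^2)F_1=F_1$. It follows that $F_3=qF_2-q^2F_1$, which is (3.2). ∎

Fix a Hermitian norm on $E$. For two edges $e,e'$ at a vertex $v$, put
$$D(w,v)=|F(w,e)-F(w,e')|.$$
By (3.2), this does not depend on the pair of edges.

## 4. Spanning forests and a priori estimates

### 4.1. Forests

The faces of a web are properly coloured by $\mathbb Z/3$, with colour $j$ along $I_j$. Here $I_0$ and $I_n$ count as one interval.

Fix a colour $j$. We define a planar directed graph whose *nodes* are the faces of colour $j$. Its *arrows* are the edges of $w$ that border no such face. At a trivalent vertex, an arrow is prolonged into the face of colour $j$ at that vertex. An arrow ending on the boundary ends at a new node, called an *exit*. An arrow starting on the boundary is discarded.

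Let $\rho$ be a set of boundary intervals of colour $j$. The *roots* are the exits and the faces adjacent to an interval of $\rho$. A *forest* is a choice of one outgoing arrow at each other node, without cycles. Let $T_\rho(w)$ be the number of forests.

Let $v$ be a source, and let $\varepsilon$ be the arrow starting at $v$. Call its tail $a$, and insert a node $o$ in its middle. Let $N_\rho(w,v)$ be the number of forests in which $a$ and $o$ have different roots. For a sink $v$ we first reverse all edges of $w$; everything below applies to both orientations.

By convention, $T_\rho=N_\rho=0$ if $w$ has a closed component, or if one face is adjacent to two intervals of $\rho$.

**Lemma 4.1.** The number $T_\rho$ satisfies the digon relation, and it satisfies the square relation in every web without digons. The same holds for $N_\rho(\cdot,v)$ if $v$ is not a corner of the removed face. In particular,
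$$T_\rho(w)=\sum_\lambda C_\lambda(w)T_\rho(\lambda)\le K\|w\|.$$

*Proof.* A digon of colour $j$ is a node with one incoming and one outgoing arrow, and it can be suppressed. A digon of another colour carries a loop arrow, which no forest uses.

Consider a square of colour different from $j$. Two of its sides are opposite arrows between its neighbours of colour $j$. One resolution deletes these arrows and the other contracts them. Forests using neither arrow correspond to the first resolution, and forests using one of them to the second. There are none of the latter if the two neighbours coincide or are both roots, in agreement with our convention.

Now let the square $s$ have colour $j$. Its incoming arrows $\iota_1,\iota_2$ alternate with its outgoing arrows $\omega_1,\omega_2$. The resolutions join incoming to outgoing arrows in the two possible ways. Fix the choices of all other nodes, and assume that they contain no cycle.

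If at most one of $\iota_1,\iota_2$ is chosen, the two choices at $s$ match the two resolutions, and all roots are preserved. Suppose both are chosen, and follow the chosen arrows from $\omega_1$ and from $\omega_2$. If one of these paths returns to $s$, there is the same number of completions, zero or one, before and after resolving, with the same roots.

Otherwise the two paths end at roots $R_1,R_2$. The roots reached through $(\iota_1,\iota_2)$ are then $(R_1,R_1)$ or $(R_2,R_2)$ in $w$, and $(R_1,R_2)$ or $(R_2,R_1)$ in the resolutions. This preserves $T_\rho$. It preserves $N_\rho$ unless the paths from $a$ and $o$ enter $s$ by different arrows. In that case, these paths and the half of $\varepsilon$ between $a$ and $o$ form a simple closed curve. It separates $\omega_1$ from $\omega_2$ and is not crossed by the paths to $R_1,R_2$. This is impossible, since all roots are attached to the boundary of the disc.

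In the remaining cases where a resolution creates a closed component, that component is surrounded by a face of colour different from $j$. As $w$ has no digon, the component encloses a node, and this node cannot reach a root. The count is then zero, as the convention requires. ∎

**Lemma 4.2.** Suppose that $w$ has no closed component, and that $\rho$ contains exactly one interval of each boundary face of colour $j$. Then every node has a directed path to a root. In particular $T_\rho(w)>0$ and $\|w\|>0$.

*Proof.* The nodes without such a path are interior faces, and no arrow leaves their set. Every interior face has as many incoming as outgoing edges, so no edge enters the set either. If the set were nonempty, the boundaries of these faces and the arrows between them would contain a closed component. ∎

### 4.2. Forests control the observable

**Proposition 4.3.** For every web $w$, vertex $v$ and colour $j$,
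$$D(w,v)\le K\sum_\rho N_\rho(w,v).$$
If the face $a$ is adjacent to $I_i$, the sum may be restricted to the sets $\rho$ containing $I_i$.

*Proof.* By Lemma 3.2, $D(w,v)=0$ if $w$ has a closed component or $v$ is a corner of a digon. Otherwise we remove a digon if there is one, and else we resolve a square not having $v$ as a corner. Under these operations $D$ is subadditive and $N_\rho$ is additive.

By induction we may thus assume that $(w,v)$ is *terminal*. This means that there is no closed component, the interior faces at $v$ have at least four sides, and all other interior faces have at least six. We show that then $D\le K$, and that $N_\rho\ge1$ for every $\rho$ as in Lemma 4.2.

*Upper bound.* Suppose that the three faces at $v$ are interior squares. Replacing their seven vertices by a single vertex $v'$ gives a smaller terminal pair $(w',v')$. For an edge $e$ at $v$, resolve the square not bordered by $e$ and apply Lemma 3.2(3). This gives
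$$F(w,e)=F(w',e')+F(w',e''),$$
where $\{e',e''\}$ runs through the three pairs of edges at $v'$ as $e$ varies. Hence $D(w,v)=D(w',v')$.

We may therefore assume that some face $f$ at $v$ is a boundary face or has at least six sides. Remove a small disc around $v$ and take the threefold cyclic cover of the remaining annulus. Fill its hole with the web dual to a lattice triangle of side three, placing the corners of the triangle at the lifts of $f$. Each lift of $f$ receives one vertex, and each lift of the other two faces receives three. The result is a reduced web with $3n$ legs. There are finitely many such webs, so finitely many pairs $(w,v)$ remain.

*Lower bound.* Build the complex dual to $w$ from unit equilateral triangles, and remove the open triangle $v$. The resulting complex is homotopy equivalent to $\partial v$. It is locally CAT(0), since every cycle in a link has length at least $2\pi$. The loop $\partial v$ is a local geodesic, since each interior vertex on it keeps at least three triangles.

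In the universal cover, $\partial v$ lifts to a geodesic line. By the CAT(0) law of cosines [BH], a geodesic that leaves this line at angles at least $\pi/2$ is at distance $t$ from it at time $t$.

Start one such geodesic at $o$, along $\varepsilon$. If $a$ is not a root, start another at $a$, bisecting the second triangle after $v$ around $a$. Both follow arrows. On reaching an interior node through some triangle, continue through the third triangle after it. This follows an outgoing arrow, and it is locally geodesic because the node has degree at least six.

The distance to $\partial v$ is bounded, so both paths end at roots. The faces visited by the first path are at distances in $\sqrt3\,(\mathbb Z+\frac12)$, and those visited by the second at distances in $\sqrt3\,\mathbb Z$. The paths therefore share no face, and hence no exit. By Lemma 4.2 they extend to a forest, so $N_\rho\ge1$. ∎

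**Corollary 4.4.** Let $\Omega_\delta\to\Omega$. Then
$$\sum_{v\text{ on a boundary face}}D(w_\delta,v)\le K\|w_\delta\|,\qquad\quad \delta^2\sum_{v\subset\Omega_\delta}D(w_\delta,v)=o(\|w_\delta\|).$$

*Proof.* Let $v$ be a corner of the boundary face $a_i$. Use the colour $i$ and sets $\rho\ni I_i$. Adding $\varepsilon$ to a forest counted by $N_\rho(w_\delta,v)$ gives a forest for $\rho\setminus\{I_i\}$, from which $v$ can be recovered. The sum of $N_\rho$ over all such sources is therefore at most $T_{\rho\setminus\{I_i\}}\le K\|w_\delta\|$. The same holds for sinks. This proves the first bound.

For the second, we always have $D\le K\|w_\delta\|$, because $N_\rho\le T_\rho$. Triangles within distance $r$ of $\partial\Omega_\delta$ thus contribute at most a constant times their area, which is small for small $r$.

Let $v$ be farther from the boundary. Sample a uniform forest by Wilson's algorithm [W], starting from $a$ and then from $o$. If their roots differ, the walk from $o$ travels distance $r/2$ without hitting the branch from $a$. In this region the graph is planar and the walk has independent centred steps in three symmetric directions. By the invariance principle, the walk makes a circuit in each large dyadic annulus around $v$ with probability bounded below. Any such circuit hits the branch. Hence $N_\rho/T_\rho\to0$ uniformly as $\delta/r\to0$, and Proposition 4.3 concludes. ∎

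**Remark 4.5.** For $n=6$, the set $\Lambda$ consists of three pairs of tripods and two webs with three forks. Direct inspection shows that the sum of the first three minus the sum of the last two is annihilated by every $H_i$ and every $T_\rho$. So the forest counts do not determine the five coefficients $C_\lambda$.

## 5. Proof of Theorem 1(1)

Let $b>0$. A coordinate of $\Gamma$ has the form $Z=\langle\Psi^*,\Gamma\rangle$, where $\Psi^*$ solves (KZ) with the opposite sign. The power law bound holds because (KZ) has regular singularities. Since $\Psi^*$ is Möbius covariant with weight $4b/3$ and $\Gamma$ with weight $-1$, the function $Z$ has weight $h$.

Write $Z=\Delta^\alpha\tilde Z$, where $\Delta=\prod_{i<j}(x_j-x_i)$. Define operators by $D_i^{(0)}=1$ and
$$D_i^{(r+1)}=\partial_iD_i^{(r)}+b\sum_{j\ne i}\frac{D_i^{(r)}-D_j^{(r)}}{x_i-x_j}.$$
These are the powers of the Dunkl operators, restricted to symmetric functions.

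**Lemma 5.1.** We have $D_m^{(3)}\tilde Z=0$ for all $m$, and $\sum_iD_i^{(2)}\tilde Z=0$.

*Proof.* Differentiating $\tilde Z$ amounts to applying
$$\nabla_i=\partial_i+b\sum_{j\ne i}\frac{P_{ij}-1}{x_i-x_j}$$
to $\Gamma$. We compute modulo the action of $\mathfrak{sl}_3$, so that a matrix acting on all factors acts as $k$ times its trace. In particular $\sum\partial_l$, $\sum\partial_l^2$ and $\sum x_l\partial_l^2$ annihilate $\Gamma$.

Let $r\in\{0,1,2\}$ and $u=\gamma^{(r)}(x_i)$. The tensor $P_{ij}\partial_i^r\Gamma$ has $\gamma(x_j)$ in the factor $i$ and $u$ in the factor $j$. Expand $\gamma(x_j)$ around $x_i$. In the term of order zero, also expand $u$ around $x_j$. This gives
$$\sum_{j\ne i}\frac{P_{ij}\partial_i^r\Gamma-\partial_j^r\Gamma}{x_i-x_j}=\sum_{j\ne i}\Big[\Big(\partial_j^{r+1}+\frac{x_i-x_j}2\partial_j^{r+2}\Big)\Gamma-(u\otimes\ell_0)_j\,\partial_i\Gamma-\frac12(u\otimes\ell_1)_j\,\partial_i^2\Gamma\Big].$$
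Here $\ell_0,\ell_1$ are the covectors with $\ell_0(\gamma(y))=1$ and $\ell_1(\gamma(y))=y-x_i$.

The first part sums to $-\partial_i^{r+1}\Gamma$. In the other two we may include $j=i$, because $\ell_0(\gamma')=\ell_1(\gamma'')=0$. They give $-k\,\delta_{r0}\,\partial_i\Gamma$ and $-\frac k2\delta_{r1}\,\partial_i^2\Gamma$. Thus
$$\nabla_i\partial_i^r\Gamma+b\sum_{j\ne i}\frac{\partial_i^r\Gamma-\partial_j^r\Gamma}{x_i-x_j}$$
is a constant multiple of $\partial_i^{r+1}\Gamma$, with a constant independent of $i$.

By induction, $D_i^{(r)}\tilde Z$ is a constant multiple of $\Delta^{-\alpha}\langle\Psi^*,\partial_i^r\Gamma\rangle$. The lemma follows from $\partial_m^3\Gamma=0$ and $\sum_i\partial_i^2\Gamma=0$. ∎

**Lemma 5.2.** We have $\Delta^{-\alpha}\mathcal M_1\Delta^\alpha=\sum_iD_i^{(2)}$ and $\Delta^{-\alpha}\mathcal D^{(m)}\Delta^\alpha=D_m^{(3)}$.

*Proof.* Let $S_i=\sum_{j\ne i}(x_i-x_j)^{-1}$ and $Q_i=\sum_{j\ne i}(x_i-x_j)^{-2}$. Conjugation replaces $\partial_i$ by $\partial_i+\alpha S_i$. Fix $m$, put $y_i=(x_m-x_i)^{-1}$ for $i\neq m$, and let $S,Q,R$ be the sums of $y_i,y_i^2,y_i^3$. Partial fractions give
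$$\sum y_iS_i=\frac{S^2-3Q}2,\qquad\sum y_i^2S_i=SQ-2R,\qquad\sum y_i(S_i^2-Q_i)=\frac{S^3}3-3SQ+\frac{8R}3,$$
$$\sum_{i\ne m}y_i\sum_{j\ne i}\frac{\partial_i+\partial_j}{x_i-x_j}=S\sum y_i\partial_i-2\sum y_i^2\partial_i-Q\partial_m .$$
The first identity and $h=2\alpha-1$ yield
$$\Delta^{-\alpha}\mathcal K_i\Delta^\alpha=D_i^{(2)}+\frac\alpha2\sum_{j\ne i}\frac{\partial_i+\partial_j}{x_i-x_j}+\frac{\alpha^2}2(S_i^2-Q_i).$$
The last two terms sum to zero over $i$, which proves the first claim.

Now substitute these formulas into $\Delta^{-\alpha}\mathcal D^{(m)}\Delta^\alpha$. The terms without derivatives are multiples of $S^3$, $SQ$ and $R$, and all three coefficients vanish. What remains is
$$\partial_m^3+2bS\partial_m^2+(b^2S^2-bQ)\partial_m-b\sum_{i\ne m}y_i\Big[(\partial_m+bS-y_i)\partial_i+D_i^{(2)}\Big].$$
This is the expansion of $D_m^{(3)}$. ∎

Thus $\mathcal D^{(m)}Z=0$ and $\mathcal M_1Z=0$. Let $\mathcal L=\sum_i(x_i^2\partial_i+2hx_i)$, which annihilates $Z$. Modulo left multiples of $\sum_i\partial_i$, we have
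$$[\mathcal K_i,\mathcal L]=4x_i\mathcal K_i+\tfrac{5h+1}2\partial_i,\qquad\text{hence}\qquad[\mathcal M_p,\mathcal L]=\mathcal M_{4xp-x^2p'}.$$
Starting from $p=1$, we obtain $\mathcal M_pZ=0$ for $p=x,x^2,x^3,x^4$. This proves Theorem 1(1). ∎

## 6. Proof of Theorem 2

Again $b=2/3$. By Lemma 4.2, $\|w_\delta\|>0$. Pass to a subsequence along which $w_\delta/\|w_\delta\|$ converges to some $C\in\mathrm W$. Its coefficients are nonnegative and sum to one. We must show that $C$ is proportional to $\mathcal Z(x)=\sum_\lambda\mathcal Z_\lambda(x)\lambda$.

### 6.1. The limit of the observable

**Proposition 6.1.** There is a bounded continuous function $f:\overline{\mathbb H}\to E$, holomorphic in $\mathbb H$, such that
$$\pi f=C,\qquad f(I_j)\subset B_jE_j^{\mathbb R}\quad(0\le j\le n).$$

*Proof.* Identify the edges of $w_\delta$ with those of the dual triangulation, and put $F_\delta(e)=F(w_\delta,e)/\|w_\delta\|$. Let $Q$ be a polynomial.

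On a lattice triangle $v$, relation (3.2) says that $F_\delta(e_l)=F_v+\tau^ld_v$, where $|d_v|\le D(w_\delta,v)/\|w_\delta\|$. The sides of $v$ are proportional to $\tau^l$, and $\sum_l\tau^{2l}=0$. Therefore
$$\sum_{e\subset\partial v}F_\delta(e)\int_edQ=O(\delta^2|d_v|).$$
Summing over $v$ and using Corollary 4.4, we get
$$\sum_{e\subset\partial\Omega_\delta}F_\delta(e)\int_edQ\longrightarrow0.\tag{6.1}$$

Define a step function $f_\delta$ on $\partial\Omega_\delta$ by giving it the value $F_\delta(a_ju)$ on each edge $uu'$ of the $j$-th arc. By Corollary 4.4, $f_\delta$ has bounded total variation, and replacing $F_\delta$ by $f_\delta$ changes (6.1) by $O(\delta)$. By Lemma 3.2(2), $f_\delta$ is bounded and takes values in $B_jE_j^{\mathbb R}$ on the $j$-th arc.

Parametrize $\partial\Omega$ by a Riemann map $\zeta$ from the unit disc, and $\partial\Omega_\delta$ by maps converging uniformly to $\zeta$. By Helly's theorem, a subsequence of $f_\delta$ converges pointwise to a function $f_\infty$ of bounded variation on the circle. Summation by parts in (6.1) gives $\int Q\circ\zeta\,df_\infty=0$.

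Polynomials are uniformly dense among the functions continuous on $\overline\Omega$ and holomorphic in $\Omega$. So $df_\infty$ annihilates the disc algebra. By the theorem of F. and M. Riesz, $df_\infty$ is absolutely continuous, and $f_\infty$ agrees off a countable set with the boundary values of a function in the disc algebra. Transport this function to $\mathbb H$. The identity $\pi f=C$ holds on the boundary, hence everywhere. ∎

### 6.2. Reduction to a polynomial problem

For $z\in\mathbb H$, regard $f(z)\in E$ as a KZ solution. Continue it from $I_0$ through $\mathbb H$ and evaluate it at $(x,z)$. Call the result $\Phi(z)$. It is an invariant of $(\mathbb C^3)^{\otimes n}\otimes\mathfrak{sl}_3$.

In the lower half-plane, do the same with $\overline{f(\bar z)}$, continuing through the lower half-plane. On $I_j$ the two definitions agree, because $B_j^{-1}f$ is real. So $\Phi$ is holomorphic on $\mathbb C\setminus\{x_1,\dots,x_n\}$.

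Let $t_i$ be the Casimir tensor coupling $z$ to $x_i$. Its eigenvalues are $-3,-1,1$, with projectors $\mathsf p_{-3},\mathsf p_{-1},\mathsf p_1$. On invariants, $\sum_it_i=-6$. Since $f$ is bounded, it follows that $\Phi(z)=O(|z|^{6b})=O(|z|^4)$ at infinity.

Near $x_i$, put $u=z-x_i$. The eigenvalues of $bt_i$ do not differ by nonzero integers. The equation in $z$ therefore has a fundamental matrix $G(u)u^{-bt_i}$, where $G=1+G_1u+\cdots$ is holomorphic and
$$G_1+b[t_i,G_1]=-b\sum_{l\ne i}\frac{t_l}{x_i-x_l}.$$
The three components of $G^{-1}\Phi$ are $O(|u|^2)$, $O(|u|^{2/3})$ and $O(|u|^{-2/3})$. They are single-valued, so they are holomorphic and vanish to orders at least $2,1,0$.

Hence $\Phi$ is a polynomial of degree at most four, and for every $i$,
$$\mathsf p_{-3}\Phi(x_i)=\mathsf p_{-1}\Phi(x_i)=0,\tag{6.2}$$
$$(4b-1)\,\mathsf p_{-3}\Phi'(x_i)=b\,\mathsf p_{-3}\sum_{l\ne i}\frac{t_l\Phi(x_i)}{x_i-x_l}.\tag{6.3}$$

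### 6.3. Uniqueness

Let $\gamma^*(z)$ be the covector with $\gamma^*(z)(\gamma(y))=(z-y)^2$. Let $\Phi^0(z)$ be the projection onto the invariants of
$$\gamma(x_1)\otimes\dots\otimes\gamma(x_n)\otimes\big(\gamma(z)\otimes\gamma^*(z)\big).$$

**Proposition 6.2.** Every polynomial of degree at most four satisfying (6.2) and (6.3) is a constant multiple of $\Phi^0$.

*Proof.* We pair $\Phi$ with invariant multilinear forms $X$ in vectors $\xi_1,\dots,\xi_n$ and a traceless matrix. It suffices to use matrices $v\otimes\theta$ with $\theta(v)=0$. By classical invariant theory, these forms are spanned by
$$X=\theta(\xi_i)\det(v,\xi_r,\xi_s)\,m,\tag{6.4}$$
where $m$ is a product of $k-1$ determinants in the remaining vectors. The Casimir tensors act by
$$(t_lX)(\xi_l,v\otimes\theta)=X(v,\xi_l\otimes\theta)-\theta(\xi_l)\sum_{p=1}^3X(e_p,v\otimes e_p^*).$$
This formula has three consequences.

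- A form divisible by $\theta(\xi_i)$ has $t_i$-eigenvalue $-3$.
- For $X$ as in (6.4), $t_rX=-X-P_{ir}X$. Hence $(t_r+3)(t_r+1)X=0$, and likewise for $s$.
- For $l\ne i$, the form $t_lX+P_{il}X$ is divisible by $\theta(\xi_i)$.

By (6.2) and the first two points,
$$\Phi(X)=(z-x_i)(z-x_r)(z-x_s)L_X(z),$$
with $L_X$ affine in $z$. Put $\nu(X)=L_X(x_i)$. By the third point, (6.3) becomes
$$(4b-1)\nu(X)+b\sum_{l\ne i,r,s}L_{P_{il}X}(x_i)=0.\tag{6.5}$$

Let $\mathsf b$ be the set of indices of one determinant in $m$. The Plücker relation $X=\sum_{l\in\mathsf b}P_{il}X$ gives
$$(z-x_i)L_X=\sum_{l\in\mathsf b}(z-x_l)L_{P_{il}X}.$$
The derivative of $(z-x_i)L_X$ is $2L_X-\nu(X)$, and similarly for the other terms. Differentiating at $z=x_i$, we find
$$2\sum_{l\in\mathsf b}L_{P_{il}X}(x_i)=\nu(X)+\sum_{l\in\mathsf b}\nu(P_{il}X).$$
Substitution in (6.5) eliminates the positions $x$:
$$\Big(4b-1+\frac{b(k-1)}2\Big)\nu(X)+\frac b2\sum_{l\ne i,r,s}\nu(P_{il}X)=0.\tag{6.6}$$

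Fix $r,s$, and let $\mathcal I_i$ be the space of invariant multilinear forms in the $\xi_l$ with $l\ne i,r,s$. Then $\nu$ is a linear functional on $\bigoplus_i\mathcal I_i$. Let $J$ send $m\in\mathcal I_i$ to $\sum_{l\neq i,r,s}P_{il}m$.

Define $\mathsf S m=\theta(\xi_i)m$ for $m\in\mathcal I_i$. For the standard Hermitian product on tensors, the components of $\mathsf S^*$ contract $\theta$ with the vectors $\xi_l$. So $\mathsf S^*\mathsf S=J+3$, and $J\ge-3$. The operator appearing in (6.6) is thus bounded below by
$$\frac{(k+4)b}2-1>0.$$
Therefore $\nu=0$.

Consequently $\Phi(X)$ is a constant multiple of $(z-x_i)^2(z-x_r)(z-x_s)$. The polynomial $\Phi^0(X)$ is a nonzero multiple of the same product. So $\Phi(X)=\varrho(X)\Phi^0(X)$ for some number $\varrho(X)$.

The four polynomials $(z-x_l)^2$, with $l\in\mathsf b\cup\{i\}$, satisfy exactly one linear relation, and all its coefficients are nonzero. The Plücker relation then forces $\varrho(P_{il}X)=\varrho(X)$.

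Similarly, the sum of (6.4) over the cyclic permutations of $(i,r,s)$ vanishes, because $\theta(v)=0$. The polynomials $z-x_i$, $z-x_r$, $z-x_s$ satisfy exactly one relation, again with nonzero coefficients. So $\varrho$ is invariant under these permutations as well.

The two kinds of moves connect all the forms (6.4) up to sign. Hence $\varrho$ is constant. ∎

### 6.4. End of the proof of Theorem 2

By (3.1), Proposition 6.2 and $\pi f=C$, we have
$$\Psi_C(x)=\Pi(x,z)\Phi(z)=\varrho\,\Pi(x,z)\Phi^0(z).$$
The left side is nonzero and independent of $z$. Every $x\in\mathcal H_n$ arises from some marked domain. Hence the rational function $\tilde\Gamma=\Pi\Phi^0$ is independent of $z$ for all $x$.

Its only possible poles are at $z=x_r$, so it is a polynomial in $x$. It is equivariant under permutations. It is homogeneous of degree $3k$, because $\Phi^0$ has degree $3k+2$.

Pair $\tilde\Gamma$ with a product of $k$ determinants. The result is antisymmetric in each of the $k$ triples. By degree, it is a constant multiple of the product of their Vandermonde determinants, which is the pairing with $\Gamma$. By equivariance, the constant is the same for all products. So $\tilde\Gamma$ is a multiple of $\Gamma$.

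Thus $\Psi_C(x)$ is proportional to $\Gamma(x)$, which means that $C$ is proportional to $\mathcal Z(x)$. The coefficients of $C$ sum to one, so $C$ does not depend on the subsequence. This proves the first limit in Theorem 2. The second follows once we know that the $\mathcal Z_\lambda$ are positive.

### 6.5. Proof of Theorem 1(2)

We have shown that $\mathcal Z(x)$ is a phase $\chi(x)$ times a nonzero nonnegative vector. Both (KZ) and $\Gamma$ are real, so $\overline{\mathcal Z}$ is obtained from $\mathcal Z$ by a constant matrix. The continuous function $\bar\chi/\chi$ takes its values among the eigenvalues of this matrix. Hence $\chi$ is constant, and we normalize it to $1$.

Let $\mathrm W'\subset\mathrm W$ be the span of the vectors $\mathcal Z(x)$. By analytic continuation and the equivariance of $\Gamma$, it is stable under the $H_i$. It is therefore stable under the operators $YY^*=H_iH_{i+1}H_i-H_i$.

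Apply $H_1\cdots H_{n-1}$ to $\mathcal Z(x)$, which makes all its webs connected. Then apply $YY^*$ on each of the first $k-1$ triples of legs. By Lemma 4.2, the result is a positive multiple of $Y^{\otimes k}$. This vector generates $\mathrm W$, so $\mathrm W'=\mathrm W$ and the $\mathcal Z_\lambda$ are linearly independent.

Finally, by Lemma 5.1, the nonnegative function $\Delta^{-\alpha}\mathcal Z_\lambda$ is annihilated by the elliptic operator
$$\sum_i\partial_i^2+2b\sum_{i<j}\frac{\partial_i-\partial_j}{x_i-x_j}.$$
It is not identically zero, so it is strictly positive by the strong maximum principle. This completes the proofs of Theorems 1 and 2. ∎
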